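# Optimal regularity and uniqueness of cylindrical tangents for the MEMS equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p>1$. We prove that every stationary solution of $\Delta u=u^{-p}+f$, and every suitable weak solution of the corresponding parabolic equation, is Hölder continuous with the optimal exponent $2/(p+1)$. Previous work assumed this. We then show that tangent functions are unique, with a power rate, at every point of the top stratum of the rupture set $\{u=0\}$. This stratum is locally a closed subset of a single $C^{1,\beta}$ submanifold of codimension two, and the rest of the rupture set has codimension at least three. As a consequence, almost every time slice of the parabolic rupture set is $(n-2)$-rectifiable, for all $n$ and $p$.

## 1. Introduction

Throughout, $n\ge2$, $p>1$, and
$$\alpha=\frac2{p+1},\qquad F(u)=-\frac{u^{1-p}}{p-1},\qquad e(u)=\tfrac12|\nabla u|^2+F(u).$$

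Let $f\in L^2_{\rm loc}$. Following [GW1], a function $u\ge0$ with $u\in H^1_{\rm loc}$ and $u^{-p}\in L^1_{\rm loc}$ is a *stationary solution* of
$$\Delta u=u^{-p}+f \tag{1.1}$$
if (1.1) holds in distributions and, for all vector fields $Y\in C_c^1$,
$$\int e(u)\operatorname{div}Y-DY(\nabla u,\nabla u)-f\,Y\cdot\nabla u=0. \tag{1.2}$$

A function $u(X,t)\ge 0$ with $u\in H^1_{\rm loc}$ and $u^{-p}\in L^1_{\rm loc}$ in space-time is a *suitable weak solution* of
$$u_t=\Delta u-u^{-p}-f(X) \tag{1.3}$$
if almost every time slice is a stationary solution with $f$ replaced by $u_t+f$, and
$$\iint e(u)\chi_t\ \ge\iint (u_t^2+fu_t)\chi+u_t\nabla u\cdot\nabla\chi\qquad\text{for }0\le\chi\in C_c^\infty . \tag{1.4}$$
For $f=0$ this is equivalent, by Fubini's theorem and mollification, to the definitions in [WY, WZ]. A stationary solution is a time-independent suitable weak solution.

The *rupture set* is $Z=\{u=0\}$. Equation (1.1) is invariant under
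$$u_{X,\rho}(Y)=\rho^{-\alpha}u(X+\rho Y),\qquad f_{X,\rho}(Y)=\rho^{2-\alpha}f(X+\rho Y).$$
A *tangent function* at $X\in Z$ is a limit of $u_{X,\rho_i}$ with $\rho_i\to0$. Write $X=(x,y)\in\mathbb R^2\times\mathbb R^{m}$, where $m=n-2$, and let $(r,\theta)$ be polar coordinates in $x$. The *cylinders* are the rotations of the stationary solution
$$u_0=\alpha^{-\alpha}r^\alpha .$$

### Previous results

Dávila, Wang and Wei [DWW] proved a priori $C^\alpha$ bounds for smooth positive solutions. For stationary solutions *assumed* to be $C^\alpha$, they showed $\dim Z\le n-2$. Wang and Yi [WY] proved the parabolic analogues, with the same assumption on weak solutions.

The strongest structure theorem is due to Wang and Zhang [WZ]. Still assuming $u\in C^\alpha$, they proved that $Z$ is $(n-2)$-rectifiable and obtained sharp Minkowski bounds. They deduced rectifiability of almost every time slice when $n=3$ and $p>3$. They state two open problems: whether stationary solutions are Hölder continuous, and whether almost every time slice is rectifiable in general. They also note that tangent functions might depend on the sequence of scales.

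Isolated ruptures in the plane are studied in [LZ] and the references there. I know of no earlier uniqueness theorem for cylindrical tangent functions when $n\geq3$.

### New results

Fix $q\ge2$ with $\gamma:=2-\alpha-n/q>0$. The inequality $\gamma>0$ is the integrability condition of [WZ]. Let $Q_\rho=B_\rho\times(-\rho^2,\rho^2)$.

**Theorem A.** *Let $u$ be a suitable weak solution of (1.3) in $Q_2$ with $\|u\|_{L^1(Q_2)}+\|f\|_{L^q(B_2)}\le\Lambda$. Then $\|u\|_{C^{\alpha,\alpha/2}(Q_1)}\le C(n,p,q,\Lambda)$. In particular, every stationary solution of (1.1) with $f\in L^q_{\rm loc}$ lies in $C^\alpha_{\rm loc}$.*

Thus the results of [DWW, WY, WZ] quoted above hold without their Hölder hypothesis.

**Theorem B.** *Let $u$ be a stationary solution of (1.1) with $f\in L^q_{\rm loc}$. Let $\Sigma$ be the set of points of $Z$ at which some tangent function is a cylinder. There is $\beta=\beta(n,p,q)>0$ such that:*

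1. *At every $X\in\Sigma$ the tangent function $U_X$ is unique, and $u(X+Y)=U_X(Y)+O(|Y|^{\alpha+\beta})$.*
2. *Every point of $\Sigma$ has a neighbourhood in which $\Sigma$ is a closed subset of one $(n-2)$-dimensional $C^{1,\beta}$ submanifold.*
3. *$Z\setminus\Sigma$ has Hausdorff dimension at most $n-3$. It is countable if $n=3$ and empty if $n=2$.*

**Theorem C.** *Let $u$ be a suitable weak solution of (1.3) with $f\in L^q_{\rm loc}$. For almost every $t$, the set $\{u(\cdot,t)=0\}$ is $(n-2)$-rectifiable. At $\mathcal H^{n-2}$-almost every point of this set, $u(\cdot,t)$ has a unique tangent function, which is a cylinder.*

Theorems A and C solve the two problems of [WZ]. The bound in Theorem B(3) is attained by $c|X'|^\alpha$, where $X'\in\mathbb R^3$ denotes the first three coordinates. In B(2), "closed subset" cannot be improved in this class of equations:

**Proposition D.** *For every closed $K\subset\mathbb R^{n-2}$ there is a stationary solution in $\mathbb R^n$, with $f$ continuous, such that $Z=\Sigma=\{0\}\times K$.*

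Two questions remain open here: whether $\Sigma$ can have holes when $f=0$, and whether tangent functions are unique on $Z\setminus\Sigma$.

### Method

Theorem A uses the blow-up and Liouville scheme of [NTTV, DWW, WY]. The new ingredient is Lemma 2.2, which supplies the compactness that previously came from the Hölder hypothesis.

For Theorem B, the linearization at $u_0$ is
$$\Delta w+\omega^2r^{-2}w=0,\qquad \omega^2=p\alpha^2=1-(1-\alpha)^2. \tag{1.5}$$
It has solutions such as $\cos(\omega\log r)$, which are much larger than $u_0$ near the axis. So the cylinder is unstable, and it can be desingularized even among homogeneous solutions [GW2]. The methods developed for minimal surfaces in [S1, S2, Sz] assume either that the singular set has no holes or that the cross-section is stable. Neither is available here.

We prove instead a *one-sided* Łojasiewicz inequality, Proposition 5.1. The point is that the oscillatory solutions of (1.5) strictly lower the density, while the monotonicity formula prevents this at a point of $\Sigma$.

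## 2. Proof of Theorem A

In this section sup, inf and osc are essential, and $Q_\rho(P)=P+Q_\rho$. We consider suitable weak solutions of
$$u_t=\Delta u-\varepsilon u^{-p}-g(X),\qquad\varepsilon>0,$$
for which $e=\frac12|\nabla u|^2+\varepsilon F(u)$. We call $\varepsilon+\|g\|_{L^q}$ the *size* of the solution. The function $M^{-1}u(X_0+\rho X,t_0+\rho^2t)$ is again such a solution, of size at most
$$\varepsilon\rho^2M^{-p-1}+\|g\|_{L^q}\,\rho^{2-n/q}M^{-1}. \tag{2.1}$$

On a bounded domain let $k$ be the Newtonian potential of $g$, so that $\Delta k=g$ and $\|k\|_{C^\alpha}\le C\|g\|_{L^q}$. Then $u-k$ is subcaloric, so $u$ is locally bounded. We may therefore multiply the equation by $u$:
$$\tfrac12(\Delta-\partial_t)u^2=|\nabla u|^2+\varepsilon u^{1-p}+gu. \tag{2.2}$$

Suppose that $u\le2$ in $Q_{2\rho}(P)$ and that the size is at most $\delta\le\min(1,\rho^{-2})$. Then
$$\iint_{Q_\rho(P)}\big(\varepsilon u^{-p}+|\nabla u|^2+\rho^2u_t^2\big)\le C\rho^n,\qquad \iint_{Q_\rho(P)}\varepsilon u^{1-p}\le C\rho^n(\delta\rho^2)^{1/p}. \tag{2.3}$$
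To see this, rescale to $\rho=1$. Testing the equation with a cutoff bounds $\varepsilon u^{-p}$, and Hölder's inequality then bounds $\varepsilon u^{1-p}$. Next (2.2) bounds $\nabla u$. Finally (1.4), with $\chi$ the square of a cutoff, bounds $u_t$.

### A monotonicity formula of arbitrary degree

Formulas of this kind go back to Poon [P] and Weiss [W]. Fix $P=(X_0,t_0)$, $\kappa\in\mathbb R$ and a spatial cutoff $0\le\chi\le1$. For $s>0$ let $\Gamma=(4\pi s)^{-n/2}\exp(-|X-X_0|^2/4s)$, and put
$$\langle h\rangle=\int h(X,t_0-s)\,\Gamma\chi\,dX,\qquad \xi=u_t-\frac{(X-X_0)\cdot\nabla u}{2s},$$
$$H(s)=\langle u^2\rangle,\qquad W_\kappa(s)=s^{-\kappa}\Big(s\langle e\rangle-\frac\kappa4H\Big).$$

**Lemma 2.1.** *In the sense of distributions,*
$$s^\kappa W_\kappa'\ \ge\ \frac s2\Big\langle\Big(\xi+\frac{\kappa u}{2s}\Big)^2\Big\rangle-\frac s2\langle g^2\rangle-C\langle\varepsilon u^{1-p}\rangle-\mathcal R,$$
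*where $\mathcal R=C(1+s)\int(u^2+|\nabla u|^2+u_t^2+\varepsilon u^{1-p})(\Gamma+|\nabla\Gamma|)|\nabla\chi|\,dX$.*

*Proof.* We omit the terms containing $\nabla\chi$, which make up $\mathcal R$. By (1.4),
$$\langle e\rangle'\ge\int e\chi\Delta\Gamma+\langle u_t^2+gu_t\rangle+\int\chi u_t\nabla u\cdot\nabla\Gamma .$$
Evaluate the first integral by stationarity with $Y=\chi\nabla\Gamma$. This gives
$$\langle e\rangle'\ge\langle\xi^2+g\xi\rangle-\frac1{2s}\langle|\nabla u|^2\rangle .$$
Integration by parts and (2.2) give
$$H'=-2\langle u\xi\rangle=2\langle|\nabla u|^2+\varepsilon u^{1-p}+gu\rangle. \tag{2.4}$$
With $\xi_\kappa=\xi+\kappa u/(2s)$, these combine to
$$s^\kappa W'_\kappa\ge s\langle\xi_\kappa^2+g\xi_\kappa\rangle+\Big(\frac\kappa2-\frac{1-\kappa}{p-1}\Big)\langle\varepsilon u^{1-p}\rangle .$$
Now apply Young's inequality. ∎

The proof used only (2.2), stationarity and the energy inequality.

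**Lemma 2.2.** *There are $L,\delta,C>0$, depending on $n,p,q$, with the following property. If $u$ has size at most $\delta$ in $Q_{8L}$, $u\le2$, and $\iint_{Q_{8L}\cap\{t<0\}}|u-1|\le\delta$, then $\|u^{-p}\|_{L^{n+2}(Q_1)}\le C$.*

*Proof.* Take $\kappa=1/((n+2)p+3)$, so that $\kappa<1/p$. Let $\chi=1$ on $B_L$, with support in $B_{2L}$ and $|\nabla\chi|\le1$. We choose $L$ large and then $\delta$ small. All estimates are uniform in $P\in Q_1$.

By (2.3) and the decay of $\Gamma$, the integral $\int_0^3s^{-\kappa}\mathcal R\,ds$ is as small as we like for large $L$. For $\sigma\le3/2$,
$$\int_\sigma^{2\sigma}\big(\langle\varepsilon u^{1-p}\rangle+s\langle g^2\rangle\big)ds\le C(\delta\sigma)^{1/p}. \tag{2.5}$$
For the first term, cover the time slab by cylinders of radius $\sqrt\sigma$ and sum (2.3) against the Gaussian. For the second, use $\langle g^2\rangle\le C\delta^2s^{-n/q}$ and $2-n/q>\alpha>1/p$. Since $\kappa<1/p$, the negative variation of $W_\kappa$ on $(0,3)$ is therefore as small as we like.

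The values $2<s<3$ correspond to times in $(-4,-1)$. Test (2.2), with $u^2-1$ in place of $u^2$, against a cutoff supported in $\{t<0\}$. This gives $\int_2^3\langle|\nabla u|^2\rangle\,ds\le C_L\delta$. Also $\int_2^3H\,ds\ge\frac12$ and $F\le0$. Hence $\int_2^3W_\kappa\,ds\le C_L\delta-\kappa/24$, and so
$$W_\kappa(s)\le-\kappa/48\qquad\text{for a.e. }s<2.$$
It follows that $H\ge s^\kappa/12-Cs\langle\varepsilon u^{1-p}\rangle$. By (2.5),
$$h_\sigma(P):=\frac1\sigma\int_\sigma^{2\sigma}H\,ds\ge\frac{\sigma^\kappa}{16}\qquad\text{for all }P\in Q_1,\ \sigma\le1.$$

The function $h_\sigma$ is a mollification of $\chi u^2$ at scale $\sqrt\sigma$, and $\chi u^2$ is bounded in $W^{1,1}$ by (2.3). So $\|h_\sigma-u^2\|_{L^1(Q_1)}\le C\sqrt\sigma$. By Chebyshev's inequality,
$$|Q_1\cap\{u^2<\sigma^\kappa/32\}|\le C\sigma^{1/2-\kappa}.$$
That is, $|Q_1\cap\{u<\tau\}|\le C\tau^{1/\kappa-2}=C\tau^{(n+2)p+1}$, which proves the lemma. ∎

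**Lemma 2.3.** *Let $u_i$ be locally uniformly bounded solutions in $Q_{R_i}$, where $R_i\to\infty$, with sizes tending to zero. A subsequence converges in $L^\infty_{\rm loc}$ to a continuous subcaloric function $v\ge0$ that is caloric in $\{v>0\}$. Moreover $v$ satisfies (2.2), stationarity and the energy inequality with $\varepsilon=0$ and $g=0$.*

*Proof.* By (2.3), a subsequence converges weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a subcaloric function $v$. Fix $P=(X_0,t_0)$ and put $M_\rho=\sup_{Q_\rho(P)}v$ and $v^*(P)=\lim_{\rho\to0}M_\rho$. The local maximum principle for $(u_i-k_i-M_{2\rho})_+$ gives
$$\limsup_i\ \sup_{Q_\rho(P)}u_i\le M_{2\rho}. \tag{2.6}$$

Apply the weak Harnack inequality to $M_{2\rho}-v\ge0$. For each small $\eta>0$, its mean over $Q_\rho(P)\cap\{t<t_0-2\eta^2\rho^2\}$ is at most $C_\eta(M_{2\rho}-M_{\eta\rho})$. Hence the mean of $|v-v^*(P)|$ over $Q_\rho(P)\cap\{t<t_0\}$ tends to zero with $\rho$.

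Suppose $v^*(P)>0$. Rescale $u_i$ about $P$ with $M=v^*(P)$ and a small fixed $\rho$. Lemma 2.2 applies for large $i$, so $\varepsilon_iu_i^{-p}\to0$ in $L^{n+2}$ near $P$. By linear theory, $u_i\to v$ uniformly near $P$, and $v$ is caloric there.

If $v^*(P)=0$, then $v^*$ is continuous at $P$, being nonnegative and upper semicontinuous. So $v^*$ is a continuous representative of $v$. Together with (2.6), this gives convergence in $L^\infty_{\rm loc}$.

For $z=u_i-u_j$ and a cutoff $\chi$,
$$\iint|\nabla z|^2\chi=\tfrac12\iint z^2(\Delta\chi+\chi_t)-\iint z\chi(\Delta z-z_t).$$
This tends to zero, because $\Delta z-z_t$ is bounded in $L^1_{\rm loc}$. Thus $\nabla u_i\to\nabla v$ in $L^2_{\rm loc}$. Also $\varepsilon_iu_i^{1-p}\to0$ in $L^1_{\rm loc}$ by (2.3). So the two identities and the inequality pass to the limit. ∎

Let $\mathcal L$ be the set of these limits. It is invariant under translations, parabolic dilations and multiplication by positive constants. By Lemma 2.3 and a diagonal argument, every locally bounded sequence in $\mathcal L$ has a subsequence converging locally uniformly to an element of $\mathcal L$. Call $v$ *sublinear* if $\sup_{Q_R}v=O(R^a)$ as $R\to\infty$ for some $a\in(0,1)$.

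**Lemma 2.4.** *Every sublinear $v\in\mathcal L$ is constant.*

*Proof.* If $v>0$, then $v$ is caloric, hence constant. So we must show that the class $\mathcal Z$ of sublinear $v\in\mathcal L$ that vanish somewhere, but not everywhere, is empty.

*Blow-up at a zero.* Let $v\in\mathcal Z$ and translate a zero to the origin. As in (2.3), $\iint_{Q_R}(|\nabla v|^2+v_t^2)$ grows polynomially. We may therefore take $\chi\equiv1$ in Lemma 2.1. By (2.4), $W_\kappa=\frac s4(s^{-\kappa}H)'$. So $s^{-\kappa}H$ is convex in $\log s$ for every $\kappa$.

We have $H(s)>0$ for large $s$, since otherwise the maximum principle gives $v\equiv0$. Fix $a<\kappa<b<1$. As $s^{-\kappa}H\to0$ at infinity, this convex function is nonincreasing. Hence $H>0$ everywhere and $H\ge cs^\kappa$ for $s\le1$. Convexity for every $\kappa$ now says that $\log H$ is convex in $\log s$. Its slope has a limit $N\in[0,1)$ as $s\to0$.

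Let $M(\rho)=\sup_{Q_\rho}v$. Then $\rho^{-b}M(\rho)$ tends to zero at infinity. It is unbounded near zero, since otherwise $H\le Cs^b$. So there are $\rho_i\to0$ with $M(R\rho_i)\le R^bM(\rho_i)$ for all $R\ge1$.

A subsequence of $v(\rho_iX,\rho_i^2t)/M(\rho_i)$ converges to some $h\in\mathcal Z$, for which $H=cs^N$ with $c>0$. Since $h(0)=0$, we have $N>0$. Since $W_N\equiv0$ for $h$, Lemma 2.1 gives
$$h(\lambda X,\lambda^2t)=\lambda^Nh(X,t)\qquad(t<0,\ \lambda>0). \tag{2.7}$$
The blow-up $h$ inherits every translation invariance of $v$.

*Dimension reduction.* The function $h$ vanishes at some point $(X_1,-1)$. Otherwise it is a sublinear caloric function in $\{t<0\}$, hence constant, contrary to $N>0$. Blow up $h$ at $(X_1,-1)$. Using (2.7) with $\lambda^2=1-\rho_i^2\tau$, $\tau\in\mathbb R$, we see that the limit is independent of $t$.

So $\mathcal Z$ contains time-independent functions that are homogeneous of some degree $N\in(0,1)$. Choose one whose space $V\subsetneq\mathbb R^n$ of translation invariances has maximal dimension. It has no zero $X_1\notin V$: by (2.7) with $\lambda=1+\rho_i\tau$, a blow-up there would also be invariant along $X_1$.

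It is therefore positive and harmonic on $V^\perp\setminus\{0\}$. Integrating over the unit sphere of $V^\perp$ gives $N(N+\dim V^\perp-2)=0$, which is impossible. ∎

*Proof of Theorem A.* We claim that there are $J\in\mathbb N$ and $\delta>0$ such that every solution of size at most $\delta$ in $Q_{2^J}$ satisfies
$$\operatorname{osc}_{Q_{2^j}}u\le2^{j\alpha}\ \text{ for }1\le j\le J\quad\Longrightarrow\quad\operatorname{osc}_{Q_1}u\le1 .$$

Otherwise take counterexamples $u_i$ with $J=i$ and $\delta=1/i$, and let $m_i=\inf_{Q_1}u_i$. If $m_i$ is bounded along a subsequence, then $u_i$ subconverges in $L^\infty_{\rm loc}$ to a constant, by Lemmas 2.3 and 2.4. If $m_i\to\infty$, then $\varepsilon_iu_i^{-p}\to0$ in $L^\infty_{\rm loc}$. In that case $u_i-m_i$ subconverges locally uniformly to a caloric function of sublinear growth, which is again constant. Both cases contradict $\operatorname{osc}_{Q_1}u_i>1$.

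Now let $u$ be as in the theorem, $P\in Q_1$ and $\rho_j=2^{-j-2}$. We have $u\le C\Lambda$ on $Q_{\rho_0}(P)$. Choose $K=K(n,p,q,\Lambda)$ so large that $K^{-p-1}+\Lambda/K\le\delta$ and
$$\operatorname{osc}_{Q_{\rho_j}(P)}u\le K\rho_j^\alpha$$
for $j<J$. By (2.1) with $M=K\rho_j^\alpha$, the claim extends this bound inductively to all $j$. ∎

## 3. Elliptic preliminaries

A *$\Lambda$-solution* is a stationary solution of (1.1) with $f\in L^2$ and $[u]_{C^\alpha}\le\Lambda$ on its domain. We require only $f\in L^2$ so that the results apply to time slices. Constants now depend on $n,p,\Lambda$.

For a $\Lambda$-solution in $B_2$, testing (1.1) with $\chi$ and with $(u-u(0))\chi$ gives
$$\int_{B_1}(u^{-p}+|\nabla u|^2)\le C\big(1+\|f\|_{L^1(B_2)}\big). \tag{3.1}$$
The next lemma is a variant of results in [DWW, WZ].

**Lemma 3.1.** *Let $u_i$ be locally uniformly bounded $\Lambda$-solutions with $f_i\to f$ in $L^2_{\rm loc}$. A subsequence converges locally uniformly and in $H^1_{\rm loc}$ to a stationary solution $u$ with right-hand side $f$. Moreover $F(u_i)\to F(u)$ in $L^1_{\rm loc}$.*

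*Proof.* Pass to a locally uniform limit $u$. As $\Delta u_i$ is bounded in $L^1_{\rm loc}$, the gradients converge strongly, as in Lemma 2.3. By Fatou's lemma $u^{-p}\in L^1_{\rm loc}$, so $Z=\{u=0\}$ is Lebesgue null. The functions $F(u_i)$ converge a.e. and are bounded in $L^{p/(p-1)}_{\rm loc}$, so they converge in $L^1_{\rm loc}$. Thus (1.2) passes to the limit.

The measure $\lambda=\Delta u-f\ge0$ equals $u^{-p}$ off $Z$. For $X\in Z$ we have $u\le\Lambda\rho^\alpha$ on $B_\rho(X)$. Since $\alpha p=2-\alpha$,
$$\lambda(B_\rho(X))\le C\rho^{n-2+\alpha}+\int_{B_{2\rho}(X)}|f|\le C\int_{B_{2\rho}(X)}(u^{-p}+|f|).$$
Cover a compact subset of $Z$ by such balls with bounded overlap, and let $\rho\to0$. This gives $\lambda(Z)=0$. ∎

Put
$$\phi=\tfrac18(1-|X|^2)_+^4,\qquad\psi=(1-|X|^2)_+^3,$$
so that $\nabla\phi=-\psi X$. Define
$$\Theta(u)=\int\phi\,e(u)-\frac\alpha2\int\psi u^2,\qquad\Theta_0=\Theta(u_0),$$
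$$\mathcal Du=X\cdot\nabla u-\alpha u,\qquad\mathcal D_xu=ru_r-\alpha u .$$
Testing (1.1) with $\phi u$ gives
$$\int\phi\,(|\nabla u|^2+u^{1-p}+fu)=\int\psi\,u\,X\cdot\nabla u. \tag{3.2}$$

Write $u_\rho=u_{0,\rho}$ and $f_\rho=f_{0,\rho}$, and note that $\rho\,\partial_\rho u_\rho=\mathcal Du_\rho$. At $\rho=1$ the derivative of $\int\phi\,e(u_\rho)$ is $\int[(2-2\alpha-n)\phi+|X|^2\psi]\,e(u)$. By (1.2) with $Y=\phi X$ and by (3.2), this equals $\int(\psi\,X\cdot\nabla u-\phi f)\mathcal Du$. We obtain the usual monotonicity formula [GW1, WZ]:
$$\rho\frac d{d\rho}\Theta(u_\rho)=\int\psi(\mathcal Du_\rho)^2-\phi f_\rho\mathcal Du_\rho\ \ge\ \frac12\int\psi(\mathcal Du_\rho)^2-\frac12\int_{B_1}f_\rho^2. \tag{3.3}$$

We need two rigidity statements in the plane. The periodic solutions of the ODE in the first are known (see [A]). We give a short proof, and show that stationarity excludes the exceptional family at $p=3$.

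**Lemma 3.2.** *The only $\alpha$-homogeneous $\Lambda$-solution in $\mathbb R^2$ with $f=0$ is $u_0$.*

*Proof.* Write the solution as $h=r^\alpha w(\theta)=\alpha^{-\alpha}(rz(\theta))^\alpha$. Since $w\in C^\alpha$, $w^{-p}\in L^1$ and $\alpha p>1$, we have $w>0$. The equation is $w''+\alpha^2w=w^{-p}$, or equivalently
$$z(z''+z)=\alpha+(1-\alpha)(z^2+z'^2).$$
Differentiating the last equation shows that $z''+z=cz^{1-2\alpha}$ for a constant $c>0$.

Suppose $z$ is not constant. After a rotation it is even, has least period $2\pi/j$, and satisfies $z'<0$ on $(0,\pi/j)$. Now
$$(z')''+\big(1-c(1-2\alpha)z^{-2\alpha}\big)z'=0,\qquad (w^2)'''+\big(4\alpha^2-(3-p)w^{-p-1}\big)(w^2)'=0.$$
If $p\ge3$ the first coefficient is at most $1$. If $p<3$ the second is less than $4$. In both cases Sturm comparison gives $j=1$.

Since $\int z^{1-2\alpha}\cos\theta\,d\theta=0$ and $z$ decreases on $(0,\pi)$, we must have $\alpha=\frac12$. Then $z=c+b\cos\theta$ with $b>0$ and $c^2-b^2=1$. Apply (1.2) with $Y=\chi(r)\mathbf e_1$, where $\chi=1$ near $0$:
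$$0=\int_{S^1}\big(e(h)\cos\theta-h_rh_{x_1}\big)=-\frac c2\int_0^{2\pi}\frac{b+c\cos\theta}{c+b\cos\theta}\,d\theta=-\frac{\pi c(c-1)}b .$$
This is impossible, since $c>1$. ∎

From now on, $\mu=\frac12\min(\alpha,1-\alpha)$.

**Lemma 3.3.** *Let $u$ be a $\Lambda$-solution in $\mathbb R^2$ with $f=0$. If $v=u-u_0$ satisfies $\int_{R/2<r<R}v^2=O(R^{3\mu})$ as $R\to\infty$, then $v=0$.*

*Proof.* We combine the Pohozaev identity with the isoperimetric inequality, an idea due to Lions [L].

By the hypothesis and the Hölder bound, $u_R\to u_0$ uniformly on annuli as $R\to\infty$. Linear estimates then give
$$|v|+r|\nabla v|=O(r^{-\sigma}),\qquad\sigma=1-\tfrac32\mu>\max(\alpha,1-\alpha).$$
So for large $t=u_0(R)$, the level set $\{u=t\}$ is a smooth curve at distance $O(R^{1-\alpha-\sigma})=o(1)$ from $\partial B_R$. Equation (1.1), and (1.2) with $Y$ a cutoff of $x$, give
$$I(t):=\int_{u<t}u^{-p}=\int_{u=t}|\nabla u|=2\pi\alpha t\,\big(1+O(R^{-\alpha-\sigma})\big),$$
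$$\int_{u<t}(F(t)-F(u))=\frac14\int_{u=t}|\nabla u|^2\,x\cdot\mathbf n=\frac\pi2\alpha^2t^2\,\big(1+O(R^{-\alpha-\sigma})\big).$$

For a.e. $s>0$ we have $I(s)=\int_{u=s}|\nabla u|$ and $I'(s)\ge s^{-p}\int_{u=s}|\nabla u|^{-1}$, by Sard's theorem and the coarea formula. Therefore
$$\int_0^ts^{-p}\Big(\int_{u=s}|\nabla u|\int_{u=s}\frac1{|\nabla u|}-4\pi|\{u<s\}|\Big)ds\le\frac{I(t)^2}2-4\pi\int_{u<t}(F(t)-F(u)).$$
The right side is $O(R^{\alpha-\sigma})$, which tends to zero. The integrand on the left is nonnegative, by the Cauchy–Schwarz and isoperimetric inequalities. So it vanishes a.e.

Hence some large level set is a circle on which $|\nabla u|$ is constant. The angular derivative of $u$ about its centre solves the linearized equation with zero Cauchy data. By analyticity, $u$ is radial about that centre outside the circle. The centre is $0$, because the level sets approach $\partial B_R$.

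In the variable $\tau=\log r$ we now have $v_{\tau\tau}+(\omega^2+O(r^{-\alpha-\sigma}))v=0$ for large $r$. So $E=v_\tau^2+\omega^2v^2$ satisfies $|E_\tau|\le Cr^{-\alpha-\sigma}E$. Since $E\to0$, this forces $E\equiv0$. Thus $u=u_0$ for large $r$. Analyticity in $\{u>0\}$ propagates this equality inward to $r=0$. ∎

## 4. Estimates near a cylinder

In this section $v=u-u_0$.

**Lemma 4.1.** *For a $\Lambda$-solution in $B_2$ and $0<s\le1$,*
$$\int_{B_1\cap\{r<s\}}r^2|\nabla v|^2\le C\int_{B_2\cap\{r<2s\}}(v^2+f^2).$$

*Proof.* By a Whitney covering and scaling, it suffices to prove
$$\int_{B_c(X)}|\nabla v|^2\le C\int_{B_{2c}(X)}(v^2+f^2)\qquad\text{when }r(X)=1.$$
Here $c\le\frac14$ is chosen so that $u$ and $u_0$ oscillate by at most $u_0(X)/8$ on $B_{2c}(X)$.

If $u(X)\ge u_0(X)/2$, then $|\Delta v|\le C|v|+|f|$ on this ball, and Caccioppoli's inequality applies. Otherwise $|v|\ge u_0(X)/4$ on the ball, and the estimate follows from (3.1). ∎

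The vector field in the next proof is the one used by Simon [S1]. Let
$$G=F(u)-F(u_0)-F'(u_0)v.$$
By concavity of $F$ we have $G\le0$.

**Lemma 4.2.** *For a $\Lambda$-solution in $B_2$,*
$$2\alpha(\Theta(u)-\Theta_0)+\int\phi|\nabla_yv|^2=\int\psi\Big[\tfrac12r^2|\nabla v|^2+r^2G-\alpha v\,rv_r-\mathcal Dv\,\mathcal D_xv\Big]+\int\phi f\,\mathcal D_xv. \tag{4.1}$$
*Consequently*
$$2\alpha(\Theta(u)-\Theta_0)+\frac12\int\phi|\nabla_yv|^2\le C\int_{B_2}(v^2+f^2). \tag{4.2}$$

*Proof.* Taking $Y=\phi\,(x,0)$ in (1.2) gives
$$\int\phi\big(|\nabla_yu|^2+2F(u)\big)=\int\psi\big[r^2e(u)-(X\cdot\nabla u)\,ru_r\big]+\int\phi f\,ru_r .$$
From (3.2) and the identity $2\alpha F=2F+\alpha u^{1-p}$,
$$2\alpha\Theta(u)=2\int\phi F(u)+\alpha\int\psi u\,\mathcal Du-\alpha\int\phi fu .$$
Adding these,
$$2\alpha\Theta(u)+\int\phi|\nabla_yu|^2=\int\psi\big[r^2e(u)-\alpha u\,ru_r-\mathcal Du\,\mathcal D_xu\big]+\int\phi f\,\mathcal D_xu .$$

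Subtract the same identity for $u_0$. We have $\mathcal Du_0=\mathcal D_xu_0=0$, $r^2\nabla u_0=\alpha u_0\,(x,0)$ and $r^2u_0^{-p}=\alpha^2u_0$. So the terms in the bracket that are linear in $v$ cancel pointwise. This gives (4.1).

For (4.2), use $G\le0$, the decomposition $\mathcal Dv=\mathcal D_xv+y\cdot\nabla_yv$, the bound $\psi^2\le8\phi$, Young's inequality and Lemma 4.1. ∎

The next estimate shows that $v$ does not concentrate at the axis. It makes no assumption on $Z$. Let $\mathsf Q=(0,1)^m$, understood as a point if $m=0$.

**Lemma 4.3.** *For a $\Lambda$-solution in $\mathsf D=\{r<1\}\times\mathsf Q$ and $0<s\le1$,*
$$\int_{\mathsf D\cap\{r<s\}}v^2\le Cs^{2\mu}\int_{\mathsf D}\big(v^2+|\nabla_yv|^2+f^2\big).$$

*Proof.* Let $J_j$ be the integral of $v^2$ over $\{2^{j-1}<r<2^j\}\times\mathsf Q$. Define $\eta$ by $\eta\sum_{j\in\mathbb Z}2^{-\mu|j|}=\frac12$. We claim that, for some $L\in\mathbb N$, every $\Lambda$-solution in $\{r<2^L\}\times\mathsf Q$ satisfies
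$$J_0\le\eta\sum_{|j|\le L}2^{-2\mu j-\mu|j|}J_j+L\int\big(|\nabla_yv|^2+f^2\big). \tag{4.3}$$

Suppose $u_i$ violates (4.3) with $L=i$, and put $w_i=v_i/\sqrt{J_0}$. Then $\nabla_yw_i$ and $f_i/\sqrt{J_0}$ tend to zero in $L^2$. For $0\le j\le i$ we also have
$$J_j\le\eta^{-1}2^{3\mu j}J_0,\qquad J_{-j}\le\eta^{-1}J_0 . \tag{4.4}$$
After passing to a subsequence, there are three cases.

*Case $J_0\to\infty$.* The $v_i$ have bounded oscillation on bounded sets, so $J_j/J_0\to4^j$. This contradicts (4.4) for large $j$.

*Case $J_0\to J\in(0,\infty)$.* By Lemma 3.1 the $u_i$ subconverge to a solution with $f=0$ that is independent of $y$. This is a stationary solution in $\mathbb R^2$ different from $u_0$. By (4.4), it contradicts Lemma 3.3.

*Case $J_0\to0$.* By (4.4) and the Hölder bound, $v_i\to0$ locally uniformly in $\{r>0\}$. By linear estimates, $w_i$ subconverges there to a solution $w(x)$ of (1.5) in $\mathbb R^2\setminus\{0\}$. The Poincaré inequality in $y$ extends the $L^2$ convergence up to $\partial\mathsf Q$, so $w\ne0$.

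The $k$-th Fourier coefficient of $w$ is a combination of $r^{\pm\nu}$, where $\nu^2=k^2-\omega^2$. By (4.4) it is $O(r^{-1+3\mu/2})=o(r^{\alpha-1})$ at infinity and $O(r^{-1})$ at zero. The first bound excludes $k=0$ and $|k|=1$, where the exponents are $\pm i\omega$ and $\pm(1-\alpha)$. The two bounds together exclude $|k|\ge2$, where $|\nu|>1$. So $w=0$, a contradiction. This proves (4.3).

Return to a solution in $\mathsf D$, and let $M=\sup_{l\ge0}4^{\mu l}J_{-l}$. This is finite because $v$ is bounded. For $l\ge L$, tile $\mathsf Q$ by cubes of side $2^{-l}$, apply the rescaled form of (4.3) over each cube, and sum. We get
$$4^{\mu l}J_{-l}\le\tfrac12M+L\int_{\mathsf D}\big(|\nabla_yv|^2+f^2\big).$$
For $l<L$ we have $4^{\mu l}J_{-l}\le C\int_{\mathsf D}v^2$. Absorbing $M/2$ and summing over dyadic annuli proves the lemma. ∎

## 5. A one-sided Łojasiewicz inequality

Let $d(u)$ be the $L^2(B_2)$ distance from $u$ to the set of cylinders.

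**Proposition 5.1.** *There are $\epsilon_0,c,C>0$, depending on $n,p,\Lambda$, such that every $\Lambda$-solution in $B_2$ with $d(u)\le\epsilon_0$ satisfies*
$$\Theta(u)-\Theta_0+c\,d(u)^2\le C\int_{B_2}\big((\mathcal Du)^2+f^2\big).$$

In particular, when $f=0$, any other homogeneous solution near a cylinder has strictly smaller density.

*Proof.* Suppose not. Then there are $u_i$ with $\epsilon_i=d(u_i)\to0$ and
$$\Theta(u_i)-\Theta_0+\epsilon_i^2/i>i\int_{B_2}\big((\mathcal Du_i)^2+f_i^2\big).$$
Rotate so that $u_0$ is a closest cylinder to $u_i$. By (4.2), $\epsilon_i>0$ for large $i$, and $w_i=(u_i-u_0)/\epsilon_i$ satisfies
$$\|\mathcal Dw_i\|_{L^2(B_2)}+\epsilon_i^{-1}\|f_i\|_{L^2(B_2)}\to0,\qquad\liminf\frac{\Theta(u_i)-\Theta_0}{\epsilon_i^2}\ge0,\qquad\int\phi|\nabla_yw_i|^2\le C. \tag{5.1}$$

**Step 1: a nonzero homogeneous limit.** By Lemma 3.1, $u_i\to u_0$ locally uniformly and in $H^1_{\rm loc}$. By linear estimates, a subsequence of $w_i$ converges in $H^1_{\rm loc}(B_2\cap\{r>0\})$ to a solution $w$ of (1.5) with $\mathcal Dw=0$.

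Apply Lemma 4.3, translated and rescaled, in a box around the origin inside $B_{1/2}$. It shows that $w_i\to w$ in $L^2(B_{2\rho_0})$ for some $\rho_0=\rho_0(n)$. Integrating $\rho\,\partial_\rho(w_i)_\rho=\mathcal D(w_i)_\rho$ gives
$$\|w_i-(w_i)_{\rho_0}\|_{L^2(B_2)}\le C\|\mathcal Dw_i\|_{L^2(B_2)}\to0.$$
Hence $w_i\to w$ in $L^2(B_2)$, and $\|w\|_{L^2(B_2)}=1$.

Extend $w$ to $\mathbb R^n$ by homogeneity. The $L^2(B_R)$ norms of $w$, $\nabla_yw$ and $r\nabla w$ are finite and grow polynomially. Since $u_0$ is a closest cylinder, differentiating along rotations gives
$$\int_{B_2}w\;y_j\,\partial_{x_l}u_0=0\qquad(1\le j\le m,\ l=1,2). \tag{5.2}$$

**Step 2: two consequences of stationarity.** Divide (4.1) by $\epsilon_i^2$ and use (5.1). Away from the axis, $r^2G_i/\epsilon_i^2\to-\frac12\omega^2w^2$ in $L^1_{\rm loc}$, and near the axis $G_i\le0$. By Lemma 4.1 and the strong $L^2$ convergence, $r^2|\nabla w_i|^2$ does not concentrate at the axis. Writing $e_2=\frac12|\nabla w|^2-\frac12\omega^2r^{-2}w^2$, we obtain
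$$\int\phi|\nabla_yw|^2-\psi\,(r^2e_2-\alpha w\,rw_r)\ \le\ 0. \tag{5.3}$$

Next take $Y=g(y)\zeta(r)\mathbf e_l$ in (1.2), with $l\in\{1,2\}$, support in $B_{1/2}$, and $\zeta=1$ near $0$. Subtract the identity for $u_0$ from the one for $u_i$, and divide by $\epsilon_i$.

The term containing $f_i$ tends to zero. The only other term that reaches the axis is $\zeta(\nabla g\cdot\nabla_yw_i)\,\partial_{x_l}u_i$. It is the product of a weakly and a strongly convergent sequence in $L^2$. In the limit,
$$\int g\,\zeta'\Big(u_0^{-p}\,w\,\frac{x_l}r-u_0'\,\partial_{x_l}w\Big)=\int\zeta\,(\nabla g\cdot\nabla_yw)\,\partial_{x_l}u_0. \tag{5.4}$$
By homogeneity, the restriction on the support can be dropped. By polynomial growth, $g$ may be any Schwartz function.

**Step 3: $w$ is independent of $\theta$.** Let $g=\mathsf h(y)\exp(-|y|^2/2)$, where $\mathsf h$ is a Hermite polynomial of degree $j$, so that $\Delta\mathsf h-y\cdot\nabla\mathsf h=-j\mathsf h$. Let $T=\cos k\theta$ or $\sin k\theta$, and put
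$$a(r)=\int_{\mathbb R^m}\int_0^{2\pi}w\,T\,g\,d\theta\,dy .$$
From $\Delta w+\omega^2r^{-2}w-\mathcal Dw=0$ we get
$$a''+\Big(\frac1r-r\Big)a'-\frac{\nu^2}{r^2}a+(\alpha-j)a=0,\qquad\nu^2=k^2-\omega^2 .$$
Choose $\nu=i\omega$ for $k=0$, $\nu=\alpha-1$ for $k=1$, and $\nu\in(k-1,k)$ for $k\ge2$. Since $\nu\notin\mathbb Z$,
$$a=A_+r^\nu E_+(r^2)+A_-r^{-\nu}E_-(r^2), \tag{5.5}$$
where $E_\pm$ are entire and $E_\pm(0)=1$. The Taylor coefficients of $E_+$ satisfy
$$c_{\ell+1}=\frac{2\ell+\nu+j-\alpha}{4(\ell+1)(\ell+1+\nu)}\,c_\ell .$$

For $k\ge2$ we have $A_-=0$, because $w\in L^2_{\rm loc}$ and $\nu>1$.

For $k=1$, use $ru_0^{-p}=\alpha u_0'$. The left side of (5.4) is then a fixed nonzero multiple of
$$\int\zeta'\,r^{\nu}(ra'-\nu a)\,dr=\int\zeta'\,\big(-2\nu A_-+O(r^{2\alpha})\big)dr .$$
Replace $\zeta$ by $\zeta(r/s)$ and let $s\to0$. The right side of (5.4) tends to zero, so again $A_-=0$.

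Suppose now that $k\ge1$ and $a\ne0$. The $c_\ell$ are eventually of one sign, and $a$ grows polynomially. So the series terminates, and $2\ell+\nu+j=\alpha$ for some $\ell\ge0$. This forces $k=j=1$ and $a=A_+r^{\alpha-1}$.

By completeness of the Hermite and Fourier systems, $w$ differs from its $\theta$-average by a combination of the functions $y_j\partial_{x_l}u_0$. By (5.2), this combination is zero.

**Step 4: the oscillatory mode vanishes.** Multiply (1.5) by $\chi\,rw_r$, where $\chi$ is Lipschitz and compactly supported in $\{r>0\}$. Integration by parts gives
$$\int\chi|\nabla_yw|^2+r\chi_r\,e_2-(\nabla\chi\cdot\nabla w)\,rw_r=0 .$$
Take $\chi=\phi\zeta_s$, where $\zeta_s$ equals $0$ for $r\le s$, $\log_2(r/s)$ for $s\le r\le2s$, and $1$ for $r\ge2s$. Using $X\cdot\nabla w=\alpha w$ and $w_\theta=0$, we find
$$\int\zeta_s\big[\phi|\nabla_yw|^2-\psi(r^2e_2-\alpha w\,rw_r)\big]=\frac1{2\log2}\int_{s<r<2s}\phi\Big(w_r^2+\frac{\omega^2w^2}{r^2}-|\nabla_yw|^2\Big).$$

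As $s\to0$, the left side has a nonpositive limit, by (5.3). The contribution of $|\nabla_yw|^2$ to the right side tends to zero, since $\nabla_yw\in L^2_{\rm loc}$. The two remaining terms are nonnegative. Hence
$$b(s):=\int_{s<r<2s,\ |y|<1/2}r^{-2}w^2\to0 .$$

By homogeneity, the same integral over $|y|<R/2$ equals $R^{m+2\alpha}b(s/R)$. Summing over dyadic $R\ge1$ against the Gaussian, every coefficient $a$ with $k=0$ satisfies $\int_s^{2s}a^2\,dr/r\to0$.

But by (5.5), $a=A_+r^{i\omega}+A_-r^{-i\omega}+O(r^2)$. So $A_+=A_-=0$. Therefore $w=0$, contradicting Step 1. ∎

## 6. Proofs of Theorems B and C and Proposition D

In the next two statements $\gamma$ is any positive number, and constants may depend on it.

**Lemma 6.1.** *There are $\epsilon_1,\beta,C>0$ with the following property. Let $u$ be a $\Lambda$-solution in $B_2$, and suppose that for some $\epsilon\le\epsilon_1$,*
$$d(u)\le\epsilon,\qquad\|f_\rho\|_{L^2(B_2)}\le\epsilon\rho^\gamma\ \ (\rho\le1),\qquad\lim_{\rho\to0}\Theta(u_\rho)\ge\Theta_0 .$$
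*Then $|u-U|\le C|X|^{\alpha+\beta}$ in $B_1$ for some cylinder $U$.*

*Proof.* Put $E(\rho)=\Theta(u_\rho)-\Theta_0+\epsilon^2\rho^{2\gamma}/(4\gamma)$. By (3.3), $E$ is nondecreasing, hence nonnegative. By (4.2), $E(1)\le C\epsilon^2$. Integrating (3.3) over $[4\rho,8\rho]$ gives, for $\rho\le\frac18$,
$$\|\mathcal Du_\rho\|_{L^2(B_2)}^2\le C\big(E(8\rho)-E(\rho)\big). \tag{6.1}$$

Suppose $d(u_\rho)\le\epsilon_0$ on an interval $[\rho_*,\frac18]$. There, Proposition 5.1 and (6.1) give
$$E(\rho)\le\frac C{C+1}E(8\rho)+C\epsilon^2\rho^{2\gamma}.$$
Iterating, $E(\rho)\le C\epsilon^2\rho^{2b}$ on $[\rho_*,1]$ for some $b>0$, with constants independent of $\rho_*$. So by (6.1),
$$\|\rho\,\partial_\rho u_\rho\|_{L^2(B_2)}\le C\epsilon\rho^b\qquad(\rho_*\le\rho\le\tfrac18).$$

Integrating and using $d(u_{1/8})\le C\epsilon$, we get $d(u_\rho)\le C\epsilon\le\epsilon_0/2$ on the same interval, if $\epsilon_1$ is small. By continuity, these estimates hold for all $\rho\le\frac18$.

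Thus $u_\rho$ has a limit $U$ with $\|u_\rho-U\|_{L^2(B_2)}\le C\epsilon\rho^b$. Proposition 5.1 gives $d(u_\rho)\to0$, so $U$ is a cylinder. Interpolation with the Hölder bound gives $\|u_\rho-U\|_{L^\infty(B_1)}\le C\rho^\beta$ with $\beta=2\alpha b/(n+2\alpha)$. ∎

**Proposition 6.2.** *Let $u$ be a $\Lambda$-solution in $\Omega$. Let $S\subset\Omega$ be compact, with $\|f_{X,\rho}\|_{L^2(B_2)}\le K\rho^\gamma$ for all $X\in S$ and $\rho\le\rho_0$. Then conclusions (1)–(3) of Theorem B hold for $Z\cap S$ and $\Sigma\cap S$, with $\beta=\beta(n,p,\Lambda,\gamma)$.*

*Proof.* For $X\in Z\cap S$ put $E(X,\rho)=\Theta(u_{X,\rho})+K^2\rho^{2\gamma}/(4\gamma)$. This is continuous in $X$, nondecreasing in $\rho$ by (3.3), and bounded below by (3.1). So the density $\vartheta(X)=\lim_{\rho\to0}E(X,\rho)$ is finite and upper semicontinuous. By Lemma 3.1 and (3.3), tangent functions $h$ at $X$ exist. They are homogeneous stationary solutions with $f=0$ and $\Theta(h)=\vartheta(X)$.

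*Parts (1) and (2).* Let $X_0\in\Sigma\cap S$. Choose $\rho$ with $d(u_{X_0,\rho})+K\rho^\gamma<\epsilon_1$. The same inequality holds at all nearby $X\in Z\cap S$. By Lemma 6.1, such an $X$ lies in $\Sigma$ exactly when $\vartheta(X)\ge\Theta_0$, which is a closed condition. In that case
$$|u(X+Y)-U_X(Y)|\le C|Y|^{\alpha+\beta}\qquad(|Y|<\rho),$$
with $C$ independent of $X$. This proves (1).

Let $V_X=\{U_X=0\}$. Take $X,X'\in\Sigma\cap S$ near $X_0$, put $\ell=|X-X'|$, and let $Y\in V_{X'}$ with $|Y|\le\ell$. Comparing the two expansions at $X'+Y$ gives $U_X(X'-X+Y)\le C\ell^{\alpha+\beta}$. Hence
$$\operatorname{dist}(X'-X,V_X)\le C\ell^{1+\beta},\qquad\angle(V_X,V_{X'})\le C\ell^\beta .$$
So near $X_0$, the set $\Sigma\cap S$ is a graph over a closed subset of $V_{X_0}$ that satisfies the hypotheses of Whitney's $C^{1,\beta}$ extension theorem. This proves (2).

*Part (3).* This is Almgren's stratification argument, as in [S3, §3.4]. For $n=2$ it is immediate from Lemma 3.2, so let $n\ge3$.

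Suppose $u_{X,\rho_i}\to h$. Let $X_i=X+\rho_iY_i\in Z\cap S$, with $Y_i\to Y$ and $\liminf\vartheta(X_i)\ge\vartheta(X)$. For each $R$, monotonicity and continuity give $\limsup E(X_i,R\rho_i)\le\vartheta(X)$. Hence $E(X_i,R\rho_i)-\vartheta(X_i)\to0$. By (3.3), $h$ is homogeneous about $Y$ as well as about $0$, so $Y\cdot\nabla h=0$.

If $X\notin\Sigma$, then by Lemma 3.2 the directions of invariance of $h$ span at most $n-3$ dimensions. Arguing by contradiction, we deduce the following. For each $\eta>0$ there is $\delta=\delta(X,\eta)>0$ such that, for $\rho<\delta$, the set
$$\{X'\in Z\cap S\cap B_\rho(X):\ \vartheta(X')\ge\vartheta(X)-\delta\}$$
lies within distance $\eta\rho$ of some $(n-3)$-plane through $X$.

Split $(Z\cap S)\setminus\Sigma$ into countably many pieces, on each of which one $\delta$ works and $\vartheta$ varies by less than $\delta$. At all its points and all scales $\rho<\delta$, each piece lies within $\eta\rho$ of an $(n-3)$-plane. By the covering lemma of [S3, §3.4], such a set has dimension at most $n-3+o(1)$ as $\eta\to0$. If $n=3$ and $\eta=\frac12$, each piece is discrete. ∎

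*Proof of Theorem B.* By Theorem A, $u$ is locally a $\Lambda$-solution. Hölder's inequality gives $\|f_{X,\rho}\|_{L^2(B_2)}\le C\rho^\gamma\|f\|_{L^q}$ at every point. So Proposition 6.2 applies with $S$ any small closed ball.

Near a point of $\Sigma$, we may first rescale so that $u$ is close to a cylinder and $f$ is small. Theorem A then bounds $\Lambda$ in terms of $n,p,q$, so $\beta=\beta(n,p,q)$. ∎

*Proof of Theorem C.* By Theorem A, almost every slice is locally a $\Lambda$-solution with right-hand side $\tilde f=u_t(\cdot,t)+f\in L^2_{\rm loc}$. By the standard density theorem for $L^1$ functions,
$$\limsup_{\rho\to0}\rho^{2-n}\int_{B_\rho(X)}\tilde f^{\,2}<\infty\qquad\text{for }\mathcal H^{n-2}\text{-a.e. }X .$$
At such a point, $\|\tilde f_{X,\rho}\|_{L^2(B_2)}=O(\rho^{1-\alpha})$. These points form a countable union of compact sets $S$ to which Proposition 6.2 applies with $\gamma=1-\alpha$.

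For each $S$, the set $(Z\cap S)\setminus\Sigma$ is $\mathcal H^{n-2}$-null. The set $\Sigma\cap S$ is covered by countably many $C^1$ submanifolds of dimension $n-2$, and the tangent function is unique at each of its points. ∎

*Proof of Proposition D.* Let $U(r)$ be the radial solution of $\Delta U=U^{-p}$ in $\mathbb R^2$ with $U(0)=1$. In the variable $\tau=\log r$, the function $w=r^{-\alpha}U$ solves
$$w''+2\alpha w'+\alpha^2w=w^{-p}.$$
The energy $\frac12w'^2+\frac12\alpha^2w^2-F(w)$ is proper and decreasing. So $w$ converges to the unique equilibrium $\alpha^{-\alpha}$, where the eigenvalues are $-\alpha\pm i\omega$. It follows that $V=U-u_0$ has $(r\partial_r)^jV$ bounded on $(0,\infty)$ for $j\le2$.

Choose a smooth $g:\mathbb R^m\to[0,1]$ with bounded derivatives and zero set $K$, and fix $N>2/\alpha$. For $\eta>0$ put $\lambda=(g+\eta)^N$ and
$$u^\eta=\lambda^\alpha U(r/\lambda)=u_0+\lambda^\alpha V(r/\lambda).$$
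This is a smooth positive solution of (1.1) with $f^\eta=\Delta_yu^\eta$, and $|f^\eta|\le C(g+\eta)^{N\alpha-2}$.

As $\eta\to0$, both $u^\eta$ and $f^\eta$ converge locally uniformly. By Theorem A and Lemma 3.1, the limit $u$ is a stationary solution with continuous $f$. Its zero set is $\{0\}\times K$. Finally, $|u-u_0|\le Cg^{N\alpha}\le C\operatorname{dist}(y,K)^2$, so $u_0$ is the tangent function at every zero. ∎
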